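\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\G{\mathbf G}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\fm{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Optimal transport is unique for generic $C^2$ costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On two closed manifolds of the same dimension and of arbitrary topology, a generic cost of class $C^2$ is shown to admit exactly one optimal transport plan between any two probability densities. This answers, in the $C^2$ topology, a question of McCann and Rifford. Generic costs are not twisted, and their optimal plans need not be maps. Uniqueness holds instead because the multivalued dynamics induced by the cost has no absolutely continuous invariant measure on any cyclically monotone set. We destroy all such measures by superposing many weak oscillations in the cost, each of which forces a drop in a bounded energy of the Kantorovich potential.
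\end{abstract}

\section{Introduction}

Let $M$ and $N$ be two smooth closed manifolds of the same dimension $n\ge 1$, and let $c:M\times N\to\R$ be continuous. The Kantorovich problem for probability measures $\mu$ on $M$ and $\nu$ on $N$ asks to minimize
$$
\int_{M\times N}c(x,y)\,d\gamma(x,y)
$$
over the measures $\gamma\ge0$ with marginals $\mu$ and $\nu$. The minimizers are called optimal plans. They always exist, and our subject is their uniqueness.

\begin{definition}[Uniquely minimizing costs]
The cost $c$ is {\em uniquely minimizing} if there is exactly one optimal plan whenever $\mu$ and $\nu$ are both absolutely continuous with respect to Lebesgue measure.
\end{definition}

The usual route to uniqueness is the twist condition, namely injectivity of $y\mapsto\frac{\partial c}{\partial x}(x,y)$. No smooth cost on closed manifolds satisfies it. The weaker subtwist condition \cite{GM00,CMN,AKM} also gives uniqueness, but requires one of the manifolds to be a sphere. McCann and Rifford \cite{MR} attached a multivalued dynamics to the cost, and used the limb systems of Hestir and Williams \cite{HW} to show that optimal plans are unique when its long orbits are rare. In this way they built special uniquely minimizing costs on arbitrary manifolds. They also proved that generic smooth costs have no periodic orbits, and they left open whether generic costs are uniquely minimizing.

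Two partial answers are known. If $\mu$ and $\nu$ are fixed in advance, the optimal plan is unique for generic costs in $C^k$; see Levin \cite{Levin} and \cite[Theorem 1.8]{MR}, the latter following Ma\~n\'e \cite{Mane}. The exceptional set of costs then depends on the marginals. For all marginals at once, Moameni and Rifford \cite{MoR} showed that uniquely minimizing costs are dense among continuous costs. We know of no earlier density result in the $C^2$ topology. Recall that a set is {\em residual} if it contains a countable intersection of open dense sets.

\begin{theorem}[Uniqueness is generic]\label{THM1}
The uniquely minimizing costs form a residual, hence dense, subset of $C^2(M\times N;\R)$.
\end{theorem}

\begin{corollary}[Uniqueness without maps]\label{COR1}
A generic $c\in C^2(M\times N;\R)$ is uniquely minimizing, and yet admits absolutely continuous marginals whose optimal plan is not concentrated on a graph.
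\end{corollary}

\begin{corollary}[Euclidean domains]\label{COR2}
If $Q\subset\R^n$ is a closed cube, the uniquely minimizing costs are residual in $C^2(Q\times Q;\R)$.
\end{corollary}

Theorem \ref{THM1} comes from a statement about the dynamics of \cite{MR}, which we now recall. We write $c_x$, $c_y$, $c_{xy}$ for partial derivatives. A set $S\subset M\times N$ is {\em $c$-cyclically monotone} if $\sum_i c(x_i,y_i)\le\sum_i c(x_{i+1},y_i)$ for all finite, cyclically indexed families of points $(x_i,y_i)\in S$.

\begin{definition}[Infinite chains]
An {\em infinite chain} in $S$ is a sequence $(x_k,y_k)_{k\in\Z}$ such that, for every $k$, the pairs $(x_k,y_k)$ and $(x_k,y_{k+1})$ lie in $S$, $x_k\ne x_{k+1}$, $y_k\neq y_{k+1}$, and
\begin{equation}\label{chain}
c_x(x_k,y_k)=c_x(x_k,y_{k+1}),\qquad c_y(x_k,y_{k+1})=c_y(x_{k+1},y_{k+1}).
\end{equation}
\end{definition}

\begin{theorem}[Absolutely continuous recurrence is non-generic]\label{THM2}
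There is a residual set $\mathcal C\subset C^2(M\times N;\R)$ with the following property. If $c\in\mathcal C$, $S$ is $c$-cyclically monotone, and $\PP$ is a shift-invariant probability measure carried by the infinite chains in $S$, then the law of $x_0$ under $\PP$ is not absolutely continuous.
\end{theorem}

A $C^2$ cost generates a $C^1$ dynamics, so Theorem \ref{THM2} may be compared with the theorem of Avila and Bochi \cite{AB} that a generic $C^1$ map has no absolutely continuous invariant probability. Here, however, there is no single map to perturb. The measure lives on the graph of the differential of an unknown potential $\psi$, and both $\psi$ and the branch of the dynamics used at each point can adapt to any perturbation.

Our proof measures the price of this adaptation. Add to the cost a rapid oscillation whose Hessian has small amplitude $a$. Then either some chains break, or $D^2\psi$ oscillates along one of the two halves of each chain through the perturbed region. We introduce a bounded energy which drops in both cases. Since recurrent chains are long, the drop is at least $\Lambda a^2$, with $\Lambda$ as large as we wish. On the other hand, oscillations of widely separated frequencies add up like the steps of a random walk, so about $\epsilon^2/a^2$ of them fit in a $C^2$ ball of radius $\epsilon$. The total drop $\Lambda\epsilon^2$ exceeds the available energy.

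Two ingredients are classical in spirit. Concave integrals of the Hessian are upper semicontinuous, as in the theory of affine surface area \cite{Ludwig}, and the oscillations of a Hessian are polarized, which is an elementary case of compensated compactness \cite{Tartar}. Our perturbations are small only in $C^2$, and we make no claim about the $C^k$ topology for $k\ge3$.

Section \ref{SECex} contains an example and the proofs of the corollaries. Notation is fixed in Section \ref{SECprel}. In Section \ref{SECsmooth} we control cycles and degenerate chains for generic smooth costs. Section \ref{SECred} reduces Theorems \ref{THM1} and \ref{THM2} to a perturbation result, Proposition \ref{PROPmain}. Sections \ref{SECcap} and \ref{SECenergy} give the two estimates it needs, and Section \ref{SECend} proves it.

\section{Examples and applications}\label{SECex}

The obstruction we have to remove is not periodicity. The following example realizes the familiar acyclic set which carries non-extremal measures; compare \cite[Example 4.4]{AKM}.

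\begin{example}[Non-uniqueness without cycles]
Let $M=N=\R/\Z$, let $\alpha$ be irrational, and set
$$
c(x,y)=\sin^2\bigl(\pi(y-x)\bigr)\sin^2\bigl(\pi(y-x-\alpha)\bigr).
$$
The identity and the rotation by $\alpha$ both carry Lebesgue measure optimally onto itself. The zero set of $c$ contains no periodic chain. It does contain the infinite chains $x_k=y_k=x_0+k\alpha$, which are stationary when $x_0$ is uniformly distributed.
\end{example}

\begin{proof}[Proof of Corollaries \ref{COR1} and \ref{COR2}]
By \cite[Theorem 1.1]{MR}, every cost in an open dense subset of $C^2$ admits absolutely continuous marginals whose optimal plan is not on a graph. With Theorem \ref{THM1} this gives Corollary \ref{COR1}.

Next, embed $Q$ in a flat torus $T$. The restriction map $C^2(T\times T)\to C^2(Q\times Q)$ has a bounded linear right inverse, so $C^2(T\times T)$ is the product of $C^2(Q\times Q)$ and the kernel of this map. By Theorem \ref{THM1} and the Kuratowski--Ulam theorem, a generic cost on $Q\times Q$ has a uniquely minimizing extension to $T\times T$. It is therefore uniquely minimizing.
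\end{proof}

\section{Preliminaries on potentials and chains}\label{SECprel}

We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and for the volume of sets. Fixed Riemannian metrics give meaning to distances and to $|\det c_{xy}|$.

Let $c\in C^2(M\times N;\R)$. A {\em $c$-potential} is a continuous function $\psi$ on $M$ with $\min\psi=0$ such that
$$
\psi(x)=\max_{y\in N}\{\phi(y)-c(x,y)\},\qquad\mbox{where}\quad\phi(y)=\min_{x\in M}\{\psi(x)+c(x,y)\}.
$$
Its {\em contact set} is $\Gamma(c,\psi)=\{(x,y)\mid\phi(y)-\psi(x)=c(x,y)\}$. We use the following standard facts \cite[Chapters 5, 10 and 14]{Villani}.

\begin{itemize}
\item Contact sets are $c$-cyclically monotone, and every $c$-cyclically monotone set lies in one. For given marginals, a single contact set carries all optimal plans.
\item The functions $\psi$ and $\phi$ are Lipschitz and $\psi$ is semiconvex, with constants controlled by $\|c\|_{C^2}$. On $\Gamma(c,\psi)$, the covector $-c_x(x,y)$ belongs to the subdifferential $\partial\psi(x)$, and $c_y(x,y)=d\phi(y)$ if $\phi$ is differentiable at $y$.
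\item If $c_i\to c$ in $C^1$, any sequence of $c_i$-potentials $\psi_i$ has a subsequence converging uniformly to a $c$-potential $\psi$. Limits of points of $\Gamma(c_i,\psi_i)$ then lie in $\Gamma(c,\psi)$.
\item (Alexandrov.) Almost every $x$ is {\em regular}, meaning that in a chart
$$
\partial\psi(x')\subset d\psi(x)+D^2\psi(x)(x'-x)+o(|x'-x|)
$$
for a symmetric matrix $D^2\psi(x)$. This matrix is the density of the absolutely continuous part of the distributional Hessian.
\end{itemize}

We call the points of $M\times N$ {\em edges}, and set
$$
\ell_c(x,y)=(x,-c_x(x,y))\in T^*M,\qquad r_c(x,y)=(y,c_y(x,y))\in T^*N.
$$
An edge is {\em nondegenerate} if $c_{xy}$ is invertible there. Near such an edge $\ell_c$ and $r_c$ are diffeomorphisms. Moreover $r_c\circ\ell_c^{-1}$ is symplectic, because the two pullbacks of the Liouville forms differ by $dc$.

Let $\G(c,\psi)$ be the bipartite graph whose vertices are covectors, and in which each $e\in\Gamma(c,\psi)$ joins $\ell_c(e)$ to $r_c(e)$. A {\em chain} is a nonempty walk in $\G(c,\psi)$ in which consecutive edges are distinct. Above a point $x$ where $\psi$ is differentiable, all edges meet at the single vertex $(x,d\psi(x))$.

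\section{Generic costs in smooth topology}\label{SECsmooth}

Part (a) below is a variant of \cite[Theorem 1.7]{MR}. Part (b) will keep recurrent chains away from degenerate edges.

\begin{proposition}[Cycles and degenerate edges]\label{PROPgeneric}
There is a residual set $\mathcal G\subset C^2(M\times N;\R)$, containing a dense set of $C^\infty$ costs, such that for every $c\in\mathcal G$ and every $c$-potential $\psi$:
\begin{itemize}
\item[(a)] the graph $\G(c,\psi)$ has no cycle;
\item[(b)] for almost every $x\in M$, no covector at $x$ is an interior vertex of a finite chain whose first and last edges are degenerate and whose other edges are nondegenerate.
\end{itemize}
\end{proposition}

\begin{lemma}[Overdetermined Hamilton--Jacobi equations]\label{LEMHJ}
Let $\Phi^+$ and $\Phi^-$ be smooth functions without critical points on open subsets of $T^*\R^n$. For almost every polynomial $u$ on $\R^n$ of degree at most $2n+2$, and for every semiconvex function $\psi$ on an open subset of $\R^n$, the set $E$ of regular points where
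$$
\Phi^-(x,d\psi(x))=0=\Phi^+(x,d\psi(x)+du(x))
$$
is negligible.
\end{lemma}

\begin{proof}
Suppose a smooth function $\Phi(x,p)$ vanishes at $(x,d\psi(x))$ for a.e.\ $x\in E$. Differentiating at density points gives $\Phi_x+D^2\psi\,\Phi_p=0$ a.e.\ on $E$. As $D^2\psi$ is symmetric, the Poisson bracket $\{\Phi,\Phi'\}=\Phi_p\cdot\Phi'_x-\Phi_x\cdot\Phi'_p$ of two such functions is again such a function.

Set $\Phi_0(x,p)=\Phi^+(x,p+du(x))$ and $\Phi_{i+1}=\{\Phi^-,\Phi_i\}$. For a.e.\ $x\in E$, all the $\Phi_i$ vanish at $(x,d\psi(x))$. The vectors $v^-=\Phi^-_p$ and $v^+=(\Phi_0)_p$ are nonzero there, since otherwise $d\Phi^-$ or $d\Phi_0$ would vanish. By induction, for $i\ge1$,
$$
\Phi_i(x,p)=D^{i+1}u(x)[v^+,v^-,\dots,v^-]+\mbox{a function of $x,p,du(x),\dots,D^iu(x)$}.
$$
Add to $u$ homogeneous polynomials centered at $x$, of degrees $2,\dots,2n+2$. This triangular form shows that $(\Phi_1,\dots,\Phi_{2n+1})$ is a submersion on the open set of triples $(x,p,u)$ where $v^+$ and $v^-$ are nonzero. Its zero set has codimension $2n+1$, while $(x,p)$ ranges over $2n$ dimensions. Hence it projects onto a negligible set of polynomials $u$. For all other $u$, the set $E$ is negligible.
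\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPgeneric}]
We exhibit countably many sets of costs, closed in $C^2$ and nowhere dense in $C^\infty$, outside which (a) and (b) hold. Baire's theorem in $C^2$ and in $C^\infty$ then concludes. Let $O\Subset O'$ range over a countable base of $M\times N$ made of products of coordinate balls. Choose $\zeta\in C_c^\infty(O')$ equal to $1$ near $\overline O$.

(a) For $k\ge2$ consider, with $x_0=x_k$, the function
$$
\Psi_c(x_1,y_1,\dots,x_k,y_k)=\sum_{i=1}^k\bigl[c(x_{i-1},y_i)-c(x_i,y_i)\bigr].
$$
A cycle of $\G(c,\psi)$ is a critical point of $\Psi_c$. The critical value is zero, because $c=\phi-\psi$ on its edges. These edges are distinct, so for some $O,O'$ the edge $(x_0,y_1)$ lies in $\overline O$ and the others lie outside $O'$. The costs having a critical point of this kind, with value zero, form a closed set. If $c$ is smooth, $c+t\zeta$ belongs to this set only when $-t$ is a critical value of $\Psi_c$. By Sard's theorem the set is nowhere dense in $C^\infty$.

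(b) Fix integers $1\le i<k$ and $j\ge1$. Let $E(c,\psi)$ be the set of $x\in M$ for which there is a walk $e_1,\dots,e_k$ in $\G(c,\psi)$ such that:
\begin{itemize}
\item the edges $e_i$ and $e_{i+1}$ meet at a covector over $x$;
\item $e_{i+1}\in\overline O$, and the other edges lie outside $O'$;
\item $e_1$ and $e_k$ are degenerate, and $|\det c_{xy}|\ge1/j$ on the other edges.
\end{itemize}
When (a) holds, the edges of a chain are distinct. So the exceptional points in (b) are covered by countably many of the sets $E(c,\psi)$. These sets are compact and depend upper semicontinuously on $(c,\psi)\in C^2\times C^0$. Hence the costs having a potential with $|E(c,\psi)|\ge1/j$ form a closed set. It remains to approximate any smooth cost by smooth costs outside this set.

Realize $M$ and $N$ as analytic submanifolds of Euclidean spaces \cite{Whitney}. Analytic costs are then dense in $C^\infty$; let $c$ be one. The critical values of $\ell_c$ and of $r_c$ form compact subanalytic sets of measure zero. They are therefore finite unions of submanifolds of positive codimension \cite{BM}. Let $Z$ consist of these critical values and all their iterated images under the local diffeomorphisms $r_c\circ\ell_c^{-1}$ and $\ell_c\circ r_c^{-1}$ defined by nondegenerate edges. Countably many smooth hypersurfaces cover $Z$.

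Let $\tilde c=c+\zeta(x,y)u(x)$, with $u$ a polynomial in the chart of $O'$. The costs $\tilde c$ and $c$ have the same $2$-jets outside $O'$. Near $\overline O$ they have the same mixed Hessian, $r_{\tilde c}=r_c$, and $\ell_{\tilde c}=\ell_c-du$. Let $x\in E(\tilde c,\psi)$ be regular. Following the walk from each of its two ends gives
$$
(x,d\psi(x))=\ell_c(e_i)\in Z,\qquad (x,d\psi(x)+du(x))=\ell_c(e_{i+1})\in Z.
$$
Apply Lemma \ref{LEMHJ} to local equations of each pair of our hypersurfaces. For almost every $u$, and so for arbitrarily small $u$, the set $E(\tilde c,\psi)$ is negligible for all $\tilde c$-potentials $\psi$.
\end{proof}

\section{Proof of Theorems \ref{THM1} and \ref{THM2}}\label{SECred}

Infinite chains with absolutely continuous law do not form a closed class, so we first relax the notion. Let $\Omega=(M\times N)^{\Z}$. The edges of a sequence in $\Omega$ are, in order,
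$$
\dots,(x_0,y_0),(x_0,y_1),(x_1,y_1),(x_1,y_2),\dots
$$
The sequence is an {\em orbit} of $(c,\psi)$ if its edges lie in $\Gamma(c,\psi)$, it satisfies \eqref{chain}, and two consecutive edges coincide only when they are degenerate.

Fix finite atlases of $M$ and $N$. A {\em box} $b=(U,V,V',A)$ consists of an open cube $U$ in a chart of $M$, open cubes $V\Subset V'$ in a chart of $N$, and an invertible matrix $A$. The closures of the cubes lie in the charts, and all vertices and entries are rational. Let $\mathcal O(b)$ be the open set of $C^2$ costs such that
\begin{equation}\label{adapted}
|A^{-1}|\,|c_{xy}-A|<1/2\qquad\mbox{on }\overline U\times\overline{V'}.
\end{equation}
For such costs, averaging $c_{xy}$ along segments shows that $\ell_c$ and $r_c$ are injective on $\overline U\times\overline{V'}$.

\begin{definition}[Circulations]
Fix a box $b$ and $\delta\in\{1,\frac12,\frac13,\dots\}$. A {\em circulation} for $(c,\psi)$ is a pair of measures $0\le\beta\le\PP$ carried by the orbits of $(c,\psi)$ such that:
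\begin{itemize}
\item $\PP$ is a shift-invariant probability measure;
\item $\beta$ has mass at least $\delta$ and is concentrated on $\{x_0\in\overline U,\ y_1\in\overline V\}$;
\item the law of $x_0$ under $\beta$ is at most $\delta^{-1}dx$.
\end{itemize}
When a circulation exists we say that $\psi$ {\em circulates}. The set of $C^2$ costs having a circulating potential is denoted $\mathcal N(b,\delta)$.
\end{definition}

\begin{lemma}[Limits of circulations]\label{LEMcompact}
Let $c_i$ and $c$ be $C^2$ costs with $c_i\to c$ in $C^1$. Assume each nondegenerate edge of $c$ has a neighborhood on which, for all large $i$, the cost $c_i$ is nondegenerate and $\ell_{c_i},r_{c_i}$ are injective. Given circulations $(\PP_i,\beta_i)$ for $(c_i,\psi_i)$, a subsequence of $(\psi_i,\PP_i,\beta_i)$ converges to a $c$-potential and a circulation for it. In particular, $\mathcal N(b,\delta)$ is closed in $C^2$.
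\end{lemma}

\begin{proof}
Extract uniform and weak limits. All the conditions pass to the limit, provided limits of orbits are orbits. Suppose two consecutive edges of a limit coincide and are nondegenerate. The corresponding edges of the approximating orbits eventually lie in the given neighborhood and share a vertex. They are then equal and nondegenerate, which is excluded.
\end{proof}

\begin{proposition}[Circulations can be destroyed]\label{PROPmain}
For every $b$ and $\delta$, the set $\mathcal N(b,\delta)\cap\mathcal O(b)$ has empty interior in $C^2(M\times N;\R)$.
\end{proposition}

We postpone the proof and deduce the theorems.

\begin{proof}[Proof of Theorem \ref{THM2}]
The set $\mathcal N(b,\delta)\cap\mathcal O(b)$ is relatively closed in the open set $\mathcal O(b)$, so it is nowhere dense. Let $\mathcal C$ be the residual set obtained by removing these countably many sets from $\mathcal G$.

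Suppose $c\in\mathcal C$, and let $\PP$ be a stationary measure on infinite chains in some $\Gamma(c,\psi)$ for which $x_0$ has a density. By Proposition \ref{PROPgeneric}(b), almost surely one of the edges $(x_0,y_0)$ and $(x_0,y_1)$ is nondegenerate. Reversing time by $(x_k,y_k)\mapsto(x_{-k},y_{1-k})$ if necessary, we may assume that $(x_0,y_1)$ is nondegenerate with positive probability. Then for some box, $c\in\mathcal O(b)$ and the event $\{x_0\in U,\ y_1\in V\}$ has positive probability. Let $\beta$ be the restriction of $\PP$ to the part of this event where the density at $x_0$ is at most $\delta^{-1}$. For small $\delta$ we obtain a circulation, contradicting $c\in\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
Suppose $c\in\mathcal C$ has two optimal plans $\gamma_1\ne\gamma_2$ between absolutely continuous marginals. Both are carried by one contact set $\Gamma(c,\psi)$. Let $\gamma^+$ and $\gamma^-$ be the positive and negative parts of $\gamma_1-\gamma_2$, normalized to have mass one. They are mutually singular and have the same marginals, which are absolutely continuous.

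Disintegrating them gives a stationary Markov chain $\dots,x_0,y_1,x_1,y_2,\dots$ in which $(x_k,y_{k+1})$ has law $\gamma^+$ and $(x_k,y_k)$ has law $\gamma^-$. Consecutive edges are almost surely distinct, since $\gamma^+\perp\gamma^-$. Almost surely $\psi$ and $\phi$ are differentiable at all the $x_k$ and $y_k$, which yields \eqref{chain}. This contradicts Theorem \ref{THM2}.
\end{proof}

\section{The capacity of recurrent chains}\label{SECcap}

The rest of the paper proves Proposition \ref{PROPmain}. We assume that $\mathcal N(b,\delta)\cap\mathcal O(b)$ has an interior point, and we take one, $c_0$, which is smooth and belongs to $\mathcal G$.

\subsection{The family of perturbations}

Fix $\chi\in C_c^\infty(V';[0,1])$ equal to $1$ near $\overline V$. For $0<\rho\le\epsilon$, let $\cF_\rho$ be the set of costs
$$
c_0(x,y)+W(x)\chi(y),\qquad W\in C_c^\infty(U),\quad\|W\|_{C^1}<\rho,\quad\sup|D^2W|<\epsilon.
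$$
We fix $\epsilon>0$ so small that $\cF_\epsilon\subset\mathcal N(b,\delta)\cap\mathcal O(b)$. All costs in $\cF_\epsilon$ satisfy \eqref{adapted} on a common, slightly larger product of open cubes, and they equal $c_0$ outside $U\times V'$. So Lemma \ref{LEMcompact} applies to any sequence which converges in $C^1$ within $\cF_\epsilon$.

The potentials of these costs are uniformly Lipschitz and uniformly semiconvex near $\overline U$. Their Hessians thus have uniformly bounded mass on $U$, and we may fix $C_1$ and $K$ such that all of them satisfy
\begin{equation}\label{K}
D^2\psi+C_1I\ge I\quad\mbox{on }U,\qquad\bigl|\{x\in U\mid|D^2\psi(x)|>K\}\bigr|\le\delta^2/8.
\end{equation}
{\em Constants written $C$ depend only on the data fixed so far.}

Now let $\Lambda\ge1$ be a parameter, to be chosen in Section \ref{SECend}, and take an integer $L$ with
\begin{equation}\label{L}
\tfrac12\bigl(L\delta^2/256-1\bigr)>\delta^{-1}|U|(5\Lambda+2).
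\end{equation}
Let $\cK$ be a compact set of edges which are nondegenerate for $c_0$. On $\cK$, the matrix $c_{xy}^{-1}$ is bounded uniformly over $c\in\cF_\epsilon$. Cover $\cK$ by the enlarged product of cubes and by finitely many open sets, disjoint from $U\times V'$, on which $\ell_{c_0}$ and $r_{c_0}$ are injective. A Lebesgue number $r_0>0$ of this cover has the following property, for all $c\in\cF_\epsilon$:
\begin{equation}\label{sep}
\mbox{distinct edges of $\cK$ with a common vertex are at distance at least $r_0$.}
\end{equation}
Hence, when costs converge in $C^1$ within $\cF_\epsilon$ and potentials converge uniformly, limits of chains with edges in $\cK$ are chains.

A cube $B\subset U$ is {\em clean} for $(c,\psi)$ if no chain with at most $8L$ edges, all in $\cK$, has both its ends over $\overline B$. By the preceding remark, a cube which is clean for a limit is eventually clean along the sequence.

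\begin{lemma}[Choice of scales]\label{LEMscales}
There are a set $\cK$ as above, $\rho\in(0,\epsilon]$, and a subdivision of $U$ into $m$ equal open cubes, called {\em cells}, such that for every $c\in\cF_\rho$ and every $c$-potential $\psi$:
\begin{itemize}
\item[(i)] for every circulation, the $2L$ edges between $x_0$ and $x_L$ all lie in $\cK$, except on a set of $\beta$-measure at most $\delta/16$;
\item[(ii)] the cells which are not clean have total volume at most $\delta^2/12$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider first a circulation for $c_0$. By Poincar\'e recurrence, almost every orbit which contains a degenerate edge contains one in the past and one in the future. For $\beta$-a.e.\ orbit the edge $(x_0,y_1)$ is nondegenerate, so the nearest degenerate edges on either side bound a chain as in Proposition \ref{PROPgeneric}(b). Since $x_0$ has a density under $\beta$, it follows that $\beta$-a.e.\ orbit has no degenerate edge.

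Suppose (i) failed for $\cK=\{|\det(c_0)_{xy}|\ge1/i\}$ and $\rho=\epsilon/i$, for every $i$. Lemma \ref{LEMcompact} would give a circulation for $c_0$ with the following property: for every $t>0$, the closed event that $|\det(c_0)_{xy}|\le t$ on one of the $2L$ edges has $\beta$-measure at least $\delta/16$. Letting $t\to0$ contradicts the previous paragraph. So we can fix $\cK$ such that (i) holds for all small $\rho$.

Suppose (ii) failed along a sequence in which $\rho$ and the size of the cells tend to zero. We may assume the potentials converge to a $c_0$-potential $\psi$. Let $\psi$ be differentiable at $x$. If $x$ belonged to a cell which is not clean infinitely often, a limit chain would join $(x,d\psi(x))$ to itself, and $\G(c_0,\psi)$ would contain a cycle. So almost every $x$ eventually lies in clean cells, and dominated convergence gives a contradiction.
\end{proof}

We fix these objects. {\em Constants written $C_L$ may also depend on $\Lambda$, $L$ and $\cK$.} From now on $c\in\cF_\rho$.

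\subsection{Transport of Hessians along chains}

A chain is {\em admissible} if it has at most $4L$ edges, all in $\cK$, and both its ends lie over $\overline U$. For regular $x\in U$, let $\cP(x)$ be the set of admissible chains starting at $(x,d\psi(x))$, and let $q(x)$ be their number. By \eqref{sep}, $q\le q_0$ for some constant $q_0=C_L\ge1$.

Compose the maps $r_c\circ\ell_c^{-1}$ and $\ell_c\circ r_c^{-1}$ along an admissible chain $\omega$. This gives a local symplectic map. Its derivative at the initial vertex, in the coordinates of $U$, is a symplectic matrix $R_\omega$ with $|R_\omega|\le C_L$. For a symplectic matrix $R$ with $n\times n$ blocks $R_{ij}$ and a symmetric matrix $H$, set
$$
X(R,H)=R_{11}+R_{12}H,\qquad\cM(R,H)=(R_{21}+R_{22}H)X(R,H)^{-1}.
$$
When $X(R,H)$ is invertible, $R$ maps the graph of $H$ onto the graph of the symmetric matrix $\cM(R,H)$, and $X(R,H)^{-1}=X(R^{-1},\cM(R,H))$. Evaluating the symplectic form on the graphs of $H$ and $H'$ gives
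\begin{equation}\label{mobius}
\cM(R,H')-\cM(R,H)=X(R,H)^{-T}(H'-H)\,X(R,H')^{-1}.
\end{equation}

For $\omega\in\cP(x)$, let $x_\omega$ be the base point of its last vertex, and set
$$
X_\omega=X(R_\omega,D^2\psi(x)),\qquad J_\omega=|\det X_\omega|.
$$
We call $\omega$ {\em matched} if $J_\omega\neq0$, the point $x_\omega\in U$ is regular, and $D^2\psi(x_\omega)=\cM(R_\omega,D^2\psi(x))$. Define a measure on admissible chains by
$$
\fm(S)=\int_U\#(S\cap\cP(x))\,dx,
$$
and let $\bar\fm$ be its image under reversal of chains.

\begin{lemma}[Change of variables]\label{LEMarea}
On the set of admissible chains which start over a regular point of $U$, we have $\bar\fm=J\fm$. Moreover, $\fm$-a.e.\ chain with $J\ne0$ is matched.
\end{lemma}

\begin{proof}
Split this set into countably many Borel pieces, on each of which the chain is determined by its starting point $x\in E$ and its last vertex is $(T(x),p(x))=\mathcal T(x,d\psi(x))$ for one local diffeomorphism $\mathcal T$. The map $(T,p)$ is differentiable relative to $E$, with derivative $(X_\omega,R_{21}+R_{22}D^2\psi)$. Thus $E$ is a countable union of sets on which it is Lipschitz, and the area formula \cite[3.1.8 and 3.2.5]{Federer} gives $\bar\fm=J\fm$.

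In particular, $T(x)$ is a regular point of $U$ for a.e.\ $x\in E$ with $J\ne0$. If $x$ is also a density point of $E$, differentiating $p\in\partial\psi(T)$ at $x$ shows that the chain is matched.
\end{proof}

\subsection{Both halves of a recurrent chain are large}

Choose continuous functions $w^\pm:N\to[0,1]$ as follows. The function $w^+$ equals $1$ on $\overline V$ and is supported in the interior of $\{\chi=1\}$. The function $w^-$ equals $1$ outside $V'$, and its support is disjoint from that of $\chi$. If $(x,y)$ is the first edge of $\omega$, we write $w^\pm(\omega)=w^\pm(y)$.

Let $\vartheta:[0,\infty)\to[0,1]$ be Lipschitz and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$
\Theta(R,H)=|\det X|\;\vartheta(|H|/K)\;\vartheta(|\cM|/K)\;\vartheta(|\det X|/2),
$$
with $\Theta=0$ when $X$ is singular. For $|R|\le C_L$ we have $|X^{-1}|\le C_L$ wherever $\Theta>0$, so $\Theta$ is $C_L$-Lipschitz. At regular points of $U$, define the {\em capacities}
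$$
\capa^\pm(x)=\sum_{\omega\in\cP(x)}w^\pm(\omega)\,\Theta(R_\omega,D^2\psi(x)),\qquad\kappa(x)=\min\{\capa^+(x),\capa^-(x),\Lambda\}.
$$
Roughly, they measure the relative volume reached from $x$ without much expansion, by chains which do or do not start through the perturbed region.

\begin{proposition}[Recurrence gives capacity]\label{PROPcap}
If $c\in\cF_\rho$ and $\psi$ circulates, then $|\{x\in U\mid\kappa(x)=\Lambda\}|\ge\delta^2/2$.
\end{proposition}

\begin{proof}
Fix a sign, and let $E$ be the set of regular $x\in U$ with $|D^2\psi(x)|\le K$ and $\capa^\pm(x)<\Lambda$. We claim that $\beta(x_0\in E)\le\delta/8$. Used for both signs, together with \eqref{K}, this gives $\beta(\kappa(x_0)=\Lambda)\ge\delta/2$, and the proposition follows.

Suppose the claim fails. Let $f_0$ be $d\beta/d\PP$ multiplied by the indicator of the event that $x_0\in E$ and the edges between $x_0$ and $x_L$ lie in $\cK$. Then $0\le f_0\le1$, and $\int f_0\,d\PP\ge\delta/16$ by Lemma \ref{LEMscales}(i). Let $f_k$ be $f_0$ composed with the $k$-th power of the shift. The Cauchy--Schwarz inequality and stationarity give
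\begin{equation}\label{CS}
(L\delta/16)^2\le\int\Bigl(\sum_{k=1}^Lf_k\Bigr)^2d\PP\le L+2L\sum_{k=1}^L\int f_0f_k\,d\PP.
\end{equation}

Push $f_0f_k\PP$ forward by the map which selects the chain from $x_0$ to $x_k$, reversed if the sign is $-$. Let $\QQ$ be the sum of these measures over $1\le k\le L$. They live on chains of different lengths, and under each of them both endpoints have laws at most $\delta^{-1}dx$. Hence $\QQ\le\delta^{-1}\fm$ and $\QQ\le\delta^{-1}\bar\fm$.

Also $w^\pm=1$ for $\QQ$-a.e.\ chain. For the sign $+$ this holds because $y_1\in\overline V$. For the sign $-$, we have $y_{k+1}\in\overline V$ and $y_k\ne y_{k+1}$, so $y_k\notin V'$ by injectivity of $\ell_c$ on $\overline U\times\overline{V'}$.

Let $S$ be the set of matched chains with at most $2L$ edges, both ends over $E$, and $w^\pm=1$. By Lemma \ref{LEMarea}, the total mass of $\QQ$ is at most
\begin{equation}\label{Qmass}
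\delta^{-1}\int_{S\cap\{J\le1\}}J\,d\fm+\delta^{-1}\int_{S\cap\{J>1\}}J^{-1}\,d\bar\fm.
\end{equation}
On $S\cap\{J\le1\}$ we have $J=\Theta$. The first integral is therefore at most $\int_E\capa^\pm\le\Lambda|U|$.

For the second, fix $x'\in E$ and an integer $i\ge0$. Consider the chains in $S$ which end over $x'$ and satisfy $2^i<J\le2^{i+1}$. Let $\omega$ be a longest one, starting over $x$, and let $\omega'$ be any other. Follow $\omega$, then follow $\omega'$ backwards, and cancel their common final segment. The result is a matched admissible chain with both ends over $E$ and Jacobian $J_\omega/J_{\omega'}\in(1/2,2)$. It begins with the first edge of $\omega$, because $\omega$ is not a final segment of $\omega'$. So it contributes more than $1/2$ to $\capa^\pm(x)<\Lambda$. Different $\omega'$ give different chains. Our collection thus has at most $2\Lambda+1$ elements, and the second integral is at most $|U|(2\Lambda+1)\sum_{i\ge0}2^{-i}$.

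Altogether \eqref{Qmass} is at most $\delta^{-1}|U|(5\Lambda+2)$. This contradicts \eqref{CS} and \eqref{L}.
\end{proof}

\section{Oscillations consume energy}\label{SECenergy}

For $c\in\cF_\rho$ and a $c$-potential $\psi$, define the {\em energy}
$$
\cE(c,\psi)=\int_U\Bigl(F(D^2\psi(x))+\frac{q(x)}{q_0}\Bigr)dx,\qquad F(H)=-\tr\,(H+C_1I)^{-1}.
$$
By \eqref{K}, it lies between $-n|U|$ and $|U|$. Its first term detects oscillations of the Hessian, and its second term detects the loss of chains.

Let $\Xi=\{(1,t,\dots,t^{n-1})\mid t=1,\dots,2n-1\}\subset\Z^n$. This set has $2n-1$ elements, and any $n$ of them form a basis of $\R^n$. Set
$$
g(z)=\sum_{\xi\in\Xi}\cos(\xi\cdot z),\qquad G(z)=-D^2g(z)=\sum_{\xi\in\Xi}\cos(\xi\cdot z)\,\xi\otimes\xi.
$$

\begin{proposition}[The effect of one oscillation]\label{PROPosc}
There are a constant $C_*$, independent of $\Lambda$, $L$ and $\cK$, and constants $a_0>0$ and $C_L$ with the following property. Let $c\in\cF_\rho$, let $B$ be a cell, and let $h\in C_c^\infty(B;[0,1])$ and $0<a\le a_0$. Assume that the costs
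$$
c_\lambda(x,y)=c(x,y)+a\lambda^{-2}h(x)g(\lambda x)\chi(y)
$$
belong to $\cF_\rho$ for large $\lambda$. Let $\psi_\lambda$ be $c_\lambda$-potentials converging to $\psi$ along a sequence $\lambda\to\infty$, with capacities $\kappa_\lambda$ and $\kappa$. Then along a subsequence the limit
$$
D=\lim\,\bigl[\cE(c,\psi)-\cE(c_\lambda,\psi_\lambda)\bigr]
$$
exists, and:
\begin{itemize}
\item[(i)] $D\ge0$ and $\limsup\int_U(\kappa-\kappa_\lambda)^+\,dx\le C_L(a+\sqrt D)$;
\item[(ii)] if $B$ is clean for $(c,\psi)$, then $a^2\int_Bh^2\kappa\,dx\le C_*D$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $H=D^2\psi(x)$ and $H_\lambda=D^2\psi_\lambda(x)$. Note that $c_\lambda\to c$ in $C^1$. All second derivatives converge uniformly too, except for
\begin{equation}\label{cxx}
(c_\lambda)_{xx}=c_{xx}-ah(x)\chi(y)G(\lambda x)+o(1).
\end{equation}

\medskip\noindent{\em Step 1: Chains can only be lost.}
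Let $x$ be regular for $\psi$ and all the $\psi_\lambda$. Limits of chains of $\cP_\lambda(x)$ belong to $\cP(x)$. By \eqref{sep}, two distinct chains of $\cP_\lambda(x)$ of equal length are $r_0$ apart at the first edge where they differ. So for large $\lambda$ there is an injection $\cP_\lambda(x)\to\cP(x)$ which moves chains by $o(1)$. In particular $q_\lambda(x)\le q(x)$ eventually.

Let $\iota_\lambda$ be the indicator of $\{q_\lambda\ne q\}$. When $\iota_\lambda(x)=0$ and $\lambda$ is large, each $\omega\in\cP(x)$ corresponds to one chain $\omega_\lambda\in\cP_\lambda(x)$. By \eqref{cxx},
\begin{equation}\label{Rclose}
|R_{\omega_\lambda}-R_\omega|\le C_La+o(1).
\end{equation}

\medskip\noindent{\em Step 2: The energy defect.}
The $H_\lambda$ are bounded in $L^1(U)$. Along a subsequence, the triples $(H_\lambda,\lambda x\bmod 2\pi,\iota_\lambda)$ therefore generate a Young measure \cite{Ball}. This is a family of probability measures in the variables $(H',z,\iota)$, indexed by $x$, whose means $\langle\cdot\rangle$ satisfy
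$$
\int_Uf(x,H_\lambda,\lambda x,\iota_\lambda)\,dx\longrightarrow\int_U\langle f(x,H',z,\iota)\rangle\,dx
$$
for every bounded $f$ which is measurable in $x$ and continuous in the other variables. For a.e.\ $x$, the variable $z$ is uniform on the torus and $\langle|H'|\rangle<\infty$. We may also assume that $\int q_\lambda$ converges. Put
$$
P=H+C_1I,\qquad P'=H'+C_1I,\qquad\Delta=H'-H,\qquad\Upsilon=-\langle\Delta\rangle.
$$

Let $\sigma_\lambda$ be the distributional Hessian of $\psi_\lambda$ plus $C_1I\,dx$. These nonnegative matrix-valued measures converge weakly in $U$ to a measure $\sigma$ whose absolutely continuous part is $P\,dx$. With $\vartheta_t(H')=\vartheta(|H'|/t)$ we have
\begin{equation}\label{remainder}
0\le\sigma_\lambda-\vartheta_t(H_\lambda)(H_\lambda+C_1I)\,dx\ \rightharpoonup\ \sigma-\langle\vartheta_tP'\rangle\,dx.
\end{equation}
Taking absolutely continuous parts and letting $t\to\infty$ gives $\Upsilon\ge0$ a.e.

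The identity $P'^{-1}=P^{-1}-P^{-1}\Delta P^{-1}+P^{-1}\Delta P'^{-1}\Delta P^{-1}$ yields
$$
d(x):=F(H)-\langle F(H')\rangle=\bigl\langle\tr(P^{-1}\Delta P'^{-1}\Delta P^{-1})\bigr\rangle+\tr(P^{-2}\Upsilon)\ge0.
$$
Since $|P'|\le|P|+|\Delta|$, we deduce that
\begin{equation}\label{defect}
\Bigl\langle\frac{|\Delta|^2}{1+|\Delta|}\Bigr\rangle+\tr\Upsilon\le C\,d(x)\qquad\mbox{wherever }|H|\le2K.
\end{equation}
As $F$ is bounded and continuous, $D$ exists. Step 1 and bounded convergence give
\begin{equation}\label{D}
D\ge\int_Ud(x)\,dx+\frac1{q_0}\int_U\langle\iota\rangle\,dx\ge0.
\end{equation}

If $\kappa(x)>0$, then $|H|\le2K$. At such a point, \eqref{Rclose} and the Lipschitz bound on $\Theta$ give
$$
(\kappa-\kappa_\lambda)^+\le C_L\bigl(\iota_\lambda+a+\min\{|H_\lambda-H|,1\}\bigr)+o(1).
$$
By \eqref{defect}, $\langle\min\{|\Delta|,1\}\rangle\le C\sqrt d$ there. Integrating, and using \eqref{D} and the boundedness of $D$, we obtain (i).

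\medskip\noindent{\em Step 3: Oscillations are polarized.}
Let $\xi\in\Xi$, let $\eta,\eta'$ be unit vectors with $\eta\perp\xi$, and let $\varphi\in C_c^\infty(U)$. By semiconvexity $d\psi_\lambda\to d\psi$ in $L^1$. Hence
$$
\int\varphi\cos(\lambda\xi\cdot x)\,\partial_\eta\partial_{\eta'}\psi_\lambda=-\int\partial_\eta\varphi\,\cos(\lambda\xi\cdot x)\,\partial_{\eta'}\psi_\lambda\,dx\longrightarrow0
$$
by the Riemann--Lebesgue lemma. Split $\sigma_\lambda$ as in \eqref{remainder}, and bound the nonnegative remainder by its trace. We get
$$
\Bigl|\int\varphi\,\bigl\langle\vartheta_t\cos(\xi\cdot z)\,\eta\cdot P'\eta'\bigr\rangle\,dx\Bigr|\le\int|\varphi|\,\tr\bigl(d\sigma-\langle\vartheta_tP'\rangle\,dx\bigr).
$$
Compare absolutely continuous parts, let $t\to\infty$, and use $\langle\cos(\xi\cdot z)\rangle=0$. This gives $|\langle\Delta\cos(\xi\cdot z)\rangle\eta|\le\tr\Upsilon$ for all unit $\eta\perp\xi$. Since $\Delta$ is symmetric, for a.e.\ $x$ with $|H|\le2K$ there is a real number $t_\xi$ such that
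\begin{equation}\label{polar}
\bigl|\,2\langle\Delta\cos(\xi\cdot z)\rangle-t_\xi\,\xi\otimes\xi\,\bigr|\le C\,d(x).
\end{equation}

\medskip\noindent{\em Step 4: Oscillations propagate along chains.}
Assume now that $B$ is clean for $(c,\psi)$, hence for $(c_\lambda,\psi_\lambda)$ when $\lambda$ is large. Two distinct admissible chains which start over $B$ cannot end at the same vertex. Otherwise, following one and then the other backwards would give, after cancellation, a chain with both ends over $B$. Lemma \ref{LEMarea} therefore shows that
\begin{equation}\label{before}
\int_B\sum_{\omega\in\cP_\lambda(x)}J_\omega\,f\bigl(x_\omega,\cM(R_\omega,H_\lambda)\bigr)\,dx\le\int_Uf(x,H_\lambda)\,dx
\end{equation}
for every nonnegative continuous $f(x,H')$ with compact support in $U\times\{\mbox{symmetric matrices}\}$. Here and below, terms with singular $X$ are zero. With this convention $|\det X|\,f(x,\cM)$ is a continuous function of $(x,R,H')$.

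Let $x\in B$ and $\omega\in\cP(x)$. By cleanliness, only the first edge of $\omega$ lies over $\overline B$. If $w^-(\omega)>0$, then $c_\lambda=c$ near all the edges of $\omega$, so $R_{\omega_\lambda}=R_\omega+o(1)$. If $w^+(\omega)>0$, then near the first edge $c_\lambda-c$ is a function of $x$ alone. Its effect is to translate the initial covector by its differential before the dynamics of $c$ is applied. By \eqref{cxx},
$$
R_{\omega_\lambda}=R_\omega\begin{pmatrix}I&0\\-ah(x)G(\lambda x)&I\end{pmatrix}+o(1).
$$
Accordingly, set
$$
\Delta^-=\Delta,\qquad\Delta^+=\Delta-ah(x)G(z).
$$
Multiply the terms on the left of \eqref{before} by $(1-\iota_\lambda)(w^++w^-)\vartheta_t(H_\lambda)\le1$. Let $\lambda\to\infty$, and then $t\to\infty$. We obtain
\begin{equation}\label{after}
\begin{split}
\int_B\sum_\pm\sum_{\omega\in\cP(x)}w^\pm(\omega)\Bigl\langle(1-\iota)\,|\det X(R_\omega,H+\Delta^\pm)|\,&f\bigl(x_\omega,\cM(R_\omega,H+\Delta^\pm)\bigr)\Bigr\rangle dx\\
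&\le\int_U\langle f(x,H')\rangle\,dx.
\end{split}
\end{equation}
This is an inequality between two measures tested against $f$, so it extends to all Borel $f\ge0$. We take $f(x,H')=\min\{|H'-D^2\psi(x)|^2,1\}$ if $|D^2\psi(x)|\le2K$, and $f=0$ otherwise. By \eqref{defect} and \eqref{D}, the right side is at most $CD$.

To bound the left side from below, use \eqref{mobius} to choose $s=1/C_L\le1$ with the following property. Whenever $\Theta(R_\omega,H)>0$ and $|S|\le2s$, with $S$ symmetric, we have $|\det X(R_\omega,H+S)|\ge J_\omega/2$ and
$$
\tfrac12|X_\omega^{-T}SX_\omega^{-1}|\le|\cM(R_\omega,H+S)-\cM(R_\omega,H)|\le1.
$$
Require $a_0\sup|G|\le s$, and let $\mathcal A=\{\iota=0,\ |\Delta|\le s\}$. For each $x$, define two seminorms on symmetric matrices by
$$
\|S\|_\pm^2=\sum_{\omega\in\cP(x)}w^\pm(\omega)\,\Theta(R_\omega,H)\,|X_\omega^{-T}SX_\omega^{-1}|^2,
$$
the sum being over the chains with $\Theta>0$. They satisfy $\|S\|_\pm\le C_L|S|$. For a.e.\ $x$, these chains are matched, so $\cM(R_\omega,H)=D^2\psi(x_\omega)$, and this matrix has norm at most $2K$. Since $\Theta\le J_\omega$, inequality \eqref{after} gives
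\begin{equation}\label{response}
\int_Bv(x)^2\,dx\le CD,\qquad\mbox{where}\quad v^2=\sum_\pm\bigl\langle1_{\mathcal A}\|\Delta^\pm\|_\pm^2\bigr\rangle.
\end{equation}
The constant here does not depend on $\Lambda$, $L$ or $\cK$.

\medskip\noindent{\em Step 5: One half of the chain must absorb the oscillation.}
Fix a typical $x\in B$ with $\kappa(x)>0$. If $\Theta(R_\omega,H)>0$, then $J_\omega\le4$, so the operator norm of $X_\omega^{-T}$ is at least $4^{-1/n}$. For any $n$ distinct vectors $\xi_1,\dots,\xi_n\in\Xi$, it follows that
$$
\sum_{i=1}^n\|\xi_i\otimes\xi_i\|_\pm^2=\sum_\omega w^\pm(\omega)\,\Theta(R_\omega,H)\sum_{i=1}^n|X_\omega^{-T}\xi_i|^4\ge\kappa(x)/C.
$$
So for each sign, at most $n-1$ vectors of $\Xi$ satisfy $\|\xi\otimes\xi\|_\pm^2<\kappa(x)/(nC)$. As $\Xi$ has $2n-1$ elements, we can choose $\xi\in\Xi$ for which this inequality fails for both signs.

Put $d'=d+\langle\iota\rangle$. By \eqref{defect}, $\langle1_{\mathcal A^c}(1+|\Delta|)\rangle\le C_Ld'$. Also $2\langle G(z)\cos(\xi\cdot z)\rangle=\xi\otimes\xi$. Hence \eqref{polar} gives, with errors of norm at most $C_Ld'$,
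\begin{align*}
2\langle1_{\mathcal A}\Delta^-\cos(\xi\cdot z)\rangle&=t_\xi\,\xi\otimes\xi+\mbox{error},\\
2\langle1_{\mathcal A}\Delta^+\cos(\xi\cdot z)\rangle&=(t_\xi-ah)\,\xi\otimes\xi+\mbox{error}.
\end{align*}
One of the two coefficients has modulus at least $ah/2$. Apply the corresponding seminorm and Jensen's inequality to get
$$
ah\sqrt\kappa\le Cv+C_Ld'.
$$
Multiply by $ah\sqrt\kappa\le a\sqrt\Lambda$ and use Young's inequality. This yields $a^2h^2\kappa\le Cv^2+C_La\,d'$. By \eqref{response} and \eqref{D},
$$
a^2\int_Bh^2\kappa\,dx\le CD+C_La\,q_0D.
$$
We finally decrease $a_0$ so that $C_La_0q_0\le1$. Then (ii) holds with $C_*=C+1$.
\end{proof}

\section{Proof of Proposition \ref{PROPmain}}\label{SECend}

\noindent{\em Choice of parameters.}
Set $C_2=1+\sup|G|^2$ and $\cE_0=(n+1)|U|+1$. Choose first $\tau>0$, and then $\Lambda\ge1$, such that
\begin{equation}\label{Lambda}
16C_2\tau|U|/\epsilon^2\le\delta^2/12,\qquad\tau\Lambda\delta^2>4C_*\cE_0.
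\end{equation}
This is legitimate because $C_*$ does not depend on $\Lambda$. These choices fix $L$, $\cK$, $\rho$, the $m$ cells and $a_0$.

For each cell $B$, choose $h_B\in C_c^\infty(B;[0,1])$ so that the sets $B\cap\{h_B\ne1\}$ have total volume at most $\delta^2/12$. Choose also a smooth function $\zeta$ on symmetric matrices, with values in $[0,1]$, such that $\zeta(S)=1$ for $|S|\le\epsilon/4$ and $\zeta(S)=0$ for $|S|\ge\epsilon/2$. Let $j$ be a large integer and put $a=\sqrt{\tau/j}$. We assume $a\le a_0$ and $a\sup|G|\le\epsilon/4$.

\medskip\noindent{\em Construction of the perturbation.}
Let $B_1,\dots,B_{jm}$ be the list of the $m$ cells repeated $j$ times; each repetition is called a {\em sweep}. Starting from $W_0=0$, define
$$
h_i=h_{B_i}\,\zeta(D^2W_{i-1}),\qquad W_i=W_{i-1}+a\lambda_i^{-2}h_i(x)g(\lambda_ix),\qquad c_i=c_0+W_i\chi.
$$
The frequencies $\lambda_i$ are chosen one after another, so large that the following three properties hold.

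First, $c_i\in\cF_\rho$. Indeed, $W_i-W_{i-1}\to0$ in $C^1$ as $\lambda_i\to\infty$. On the support of $h_i$ we have $|D^2W_i|\le3\epsilon/4+o(1)$, and elsewhere nothing changes.

Second, $\int_U|D^2W_i|^2\le\int_U|D^2W_{i-1}|^2+C_2a^2|B_i|$. Indeed, the cross term tends to zero by the Riemann--Lebesgue lemma. Summing gives $\int_U|D^2W_i|^2\le C_2\tau|U|$. By Chebyshev's inequality and \eqref{Lambda},
\begin{equation}\label{stopped}
\bigl|\{x\in U\mid|D^2W_i(x)|>\epsilon/4\}\bigr|\le\delta^2/12\qquad\mbox{for all }i.
\end{equation}

Third, every circulating $c_i$-potential $\psi_i$ has a {\em parent}. By this we mean a circulating $c_{i-1}$-potential $\psi_{i-1}$ such that, with $\kappa_{i-1},\kappa_i$ the corresponding capacities and
$$
D_i=\cE(c_{i-1},\psi_{i-1})-\cE(c_i,\psi_i)+\frac1{jm},
$$
the following hold:
\begin{itemize}
\item[(a)] every cell which is clean for $(c_{i-1},\psi_{i-1})$ is clean for $(c_i,\psi_i)$;
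\item[(b)] $D_i\ge0$ and $\int_U(\kappa_{i-1}-\kappa_i)^+\le C_L(a+\sqrt{D_i})$;
\item[(c)] if $B_i$ is clean for $(c_{i-1},\psi_{i-1})$, then $a^2\int_{B_i}h_i^2\kappa_{i-1}\le C_*D_i$.
\end{itemize}
If this failed for arbitrarily large $\lambda_i$, there would be a sequence of circulating potentials without parents. By Lemma \ref{LEMcompact}, a subsequence would converge to a circulating $c_{i-1}$-potential. This limit eventually satisfies (a). By Proposition \ref{PROPosc} and the margin $1/(jm)$, it also satisfies (b) and (c) far enough along a further subsequence. It is then a parent, a contradiction.

\medskip\noindent{\em Conclusion.}
The last cost $c_{jm}$ lies in $\cF_\rho\subset\mathcal N(b,\delta)$, so it has a circulating potential $\psi_{jm}$. Choose successive parents $\psi_{jm-1},\dots,\psi_0$. The sum of the $D_i$ telescopes and is at most $\cE_0$. Hence there is a sweep, consisting of the steps $k<i\le k+m$, in which
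\begin{equation}\label{quiet}
\sum_{i=k+1}^{k+m}D_i\le\frac{\cE_0}j=\frac{\cE_0a^2}\tau.
\end{equation}
By (b), the capacity hardly decreases during this sweep:
\begin{equation}\label{stable}
\int_U(\kappa_k-\kappa_{i-1})^+\,dx\le C'a\qquad\mbox{for }k<i\le k+m,
\end{equation}
where $C'=mC_L(1+\sqrt{\cE_0/\tau})$ does not depend on $j$.

Let $E$ be the set of points $x$ such that $\kappa_k(x)=\Lambda$, $|D^2W_k(x)|\le\epsilon/4$, and $x$ lies in a cell $B$ which is clean for $(c_k,\psi_k)$ and satisfies $h_B(x)=1$. Proposition \ref{PROPcap}, Lemma \ref{LEMscales}(ii), \eqref{stopped} and the choice of the $h_B$ give
$$
|E|\ge\delta^2/2-3\delta^2/12=\delta^2/4.
$$
The earlier steps of the sweep are supported in other cells, so $W_{i-1}=W_k$ on $B_i$. Thus $h_i=1$ on $E\cap B_i$. By (a), the cells meeting $E$ stay clean throughout the sweep. Sum (c) over these cells and use \eqref{stable} and \eqref{quiet}:
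$$
a^2\bigl(\Lambda\delta^2/4-mC'a\bigr)\le C_*\cE_0a^2/\tau.
$$
Divide by $a^2$ and let $j\to\infty$, so that $a\to0$. We obtain $\tau\Lambda\delta^2\le4C_*\cE_0$, contradicting \eqref{Lambda}. This proves Proposition \ref{PROPmain}, and with it Theorems \ref{THM1} and \ref{THM2}.\qed

\begin{thebibliography}{99}

\bibitem{AKM} N. Ahmad, H. K. Kim and R. J. McCann. Optimal transportation, topology and uniqueness. {\em Bull. Math. Sci.} 1 (2011), 13--32.

\bibitem{AB} A. Avila and J. Bochi. A generic $C^1$ map has no absolutely continuous invariant probability measure. {\em Nonlinearity} 19 (2006), 2717--2725.

\bibitem{Ball} J. M. Ball. A version of the fundamental theorem for Young measures. In {\em PDEs and continuum models of phase transitions}, Lecture Notes in Phys. 344, Springer, 1989, 207--215.

\bibitem{BM} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} 67 (1988), 5--42.

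\bibitem{CMN} P.-A. Chiappori, R. J. McCann and L. P. Nesheim. Hedonic price equilibria, stable matching, and optimal transport: equivalence, topology, and uniqueness. {\em Econom. Theory} 42 (2010), 317--354.

\bibitem{Federer} H. Federer. {\em Geometric measure theory}. Springer, 1969.

\bibitem{GM00} W. Gangbo and R. J. McCann. Shape recognition via Wasserstein distance. {\em Quart. Appl. Math.} 58 (2000), 705--737.

\bibitem{HW} K. Hestir and S. C. Williams. Supports of doubly stochastic measures. {\em Bernoulli} 1 (1995), 217--243.

\bibitem{Levin} V. L. Levin. On the generic uniqueness of an optimal solution in an infinite-dimensional linear programming problem. {\em Dokl. Akad. Nauk} 421 (2008), 21--23.

\bibitem{Ludwig} M. Ludwig. On the semicontinuity of curvature integrals. {\em Math. Nachr.} 227 (2001), 99--108.

\bibitem{Mane} R. Ma\~n\'e. Generic properties and problems of minimizing measures of Lagrangian systems. {\em Nonlinearity} 9 (1996), 273--310.

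\bibitem{MR} R. J. McCann and L. Rifford. The intrinsic dynamics of optimal transport. {\em J. \'Ec. polytech. Math.} 3 (2016), 67--98. Theorem numbers refer to arXiv:1505.00830.

\bibitem{MoR} A. Moameni and L. Rifford. Uniquely minimizing costs for the Kantorovitch problem. {\em Ann. Fac. Sci. Toulouse Math. (6)} 29 (2020), 507--563.

\bibitem{Tartar} L. Tartar. Compensated compactness and applications to partial differential equations. In {\em Nonlinear analysis and mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

\bibitem{Villani} C. Villani. {\em Optimal transport, old and new}. Springer, 2009.

\bibitem{Whitney} H. Whitney. Differentiable manifolds. {\em Ann. of Math.} 37 (1936), 645--680.

\end{thebibliography}

\end{document}
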